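# Almost all Auslander–Reiten components are quasi-serial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be any artin algebra. We prove that, in each length, all but finitely many almost split sequences have the form found in a tube or in a component $\mathbb ZA_\infty$. In particular, they have at most two middle terms. It follows that all but countably many components of the Auslander–Reiten quiver of $\Lambda$ are stable tubes or of shape $\mathbb ZA_\infty$. We also show that, for all but finitely many uniserial modules, the almost split sequence has an indecomposable middle term. Finally, we classify the irreducible maps between uniserial modules over any bound quiver algebra. This proves a conjecture of Boldt and Mojiri.

## 1. Introduction

Let $\Lambda$ be an artin algebra with radical $J$. For an indecomposable nonprojective module $M$, let $\alpha(M)$ be the number of indecomposable summands of $E$ in the almost split sequence $0\to\tau M\to E\to M\to0$. Modules are counted up to isomorphism.

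Boldt and Mojiri [BM] asked where uniserial modules lie in the Auslander–Reiten quiver, and how large $\alpha$ can be for them. Uniserial modules have bounded length and often come in infinite families. We determine the form of the almost split sequence for all but finitely many members of *every* family of indecomposables of bounded length.

A component of the Auslander–Reiten quiver is *regular* if it contains no projective and no injective module. It is *quasi-serial* if it has the form $\mathbb ZA_\infty$ or $\mathbb ZA_\infty/\langle\tau^r\rangle$.

**Definition.** An indecomposable module $M$ is *ordinary* if it is neither projective nor injective, and its almost split sequence has the form
$$0\longrightarrow\tau M\longrightarrow M^+\oplus M^-\longrightarrow M\longrightarrow0,$$
where $M^+$ is indecomposable and longer than both $M$ and $\tau M$, and $M^-$ is indecomposable or zero.

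The length condition says that $\tau M\to M^+$ is injective and $M^+\to M$ is surjective. It implies that $M^-$ is shorter than both $M$ and $\tau M$.

**Theorem A.** *For every artin algebra and every $d$, all but finitely many indecomposable modules $M$ of length at most $d$ are ordinary. In particular, only finitely many of them have $\alpha(M)\ge3$.*

**Theorem B.** *For every artin algebra, all but countably many components of the Auslander–Reiten quiver are quasi-serial.*

**Theorem C.** *For every artin algebra, all but finitely many modules $M$ with simple top or simple socle have $\alpha(M)=1$. In particular, this holds for all but finitely many uniserial modules.*

In Section 7 we prove Theorem D, a criterion for the radical embedding of a uniserial module to be irreducible. It allows oriented cycles, and it implies [BM, Conjecture 3.2].

### Previous results

Questions about the possible and the typical shapes of components go back to Ringel; see [R2] and the survey [L]. Quasi-seriality was known to be typical for special classes of algebras, including the following.

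- Regular components of hereditary algebras are quasi-serial [R1, ABPRS].
- For a tame algebra over an algebraically closed field, all but finitely many indecomposables of each dimension lie in homogeneous tubes (Crawley-Boevey [CB1]). This property characterizes tameness [ZX, CCWX].
- The stable components of wild blocks of group algebras [E] and of wild quantum complete intersections [BE] have tree class $A_\infty$.

For an arbitrary artin algebra, a regular component is a stable tube or has the form $\mathbb Z\Delta$ [HPR, Z], and a wide range of wild $\Delta$ occur [CBR]. Chang and Tang [CT] recently proved that a representation-infinite algebra over a perfect field has infinitely many components. Their result does not determine the shapes.

For middle terms, $\alpha\le4$ over representation-finite algebras [BB], and $\alpha\le5$ over cycle-finite algebras [MPS]. Boldt and Mojiri proved $\alpha(U)\le m$ for uniserial modules over left $m$-multiserial algebras, $m\ge2$. They proved the sufficiency half of their conjecture and part of the necessity half. They proved the full conjecture for triangular monomial algebras and for a class containing the triangular multiserial algebras.

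Theorems A–C make no assumption on the representation type, the homological properties or the base ring. Theorem A can be viewed as the counterpart of Crawley-Boevey's theorem for arbitrary algebras.

"Countably many" cannot be replaced by "finitely many" in Theorem B. The group algebra of the dihedral group of order $8$ in characteristic $2$ has infinitely many components $\mathbb ZA_\infty^\infty$ [BS]. Theorem B is vacuous for countable algebras, while Theorem A has content over countably infinite fields too. We do not decide whether only finitely many components that are not quasi-serial can contain a module of a given length.

### Method

An infinite family of $\Lambda$-modules of bounded length defines one module over an ultrapower $A$ of $\Lambda$. We restrict the modules in its component back to $\Lambda$, where they have infinite length. Two things happen.

1. Every irreducible map in the component becomes a split monomorphism or a split epimorphism (Section 3).
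2. The composition factors of a module over its $\Lambda$-endomorphism ring give a positive, additive, $\tau$-invariant function on the component (Section 4).

Together these force the component to be quasi-serial.

Several of the tools are classical. These are ultraproducts of modules [JL], modules of finite length over their endomorphism rings [CB2], the Auslander–Reiten translate of such modules [K], and the use of additive functions to determine components [HPR].

## 2. Preliminaries

### 2.1. Auslander–Reiten theory

We use the following standard facts about finitely generated modules over an artin algebra [ARS, Chapters IV–VII].

**(AR1)** An irreducible map is a proper monomorphism or a proper epimorphism. If $0\to\tau M\to E\to M\to0$ is almost split and $E'\neq0$ is a summand of $E$, then $\tau M\to E'$ and $E'\to M$ are irreducible. If $M$ lies in a regular component, then the middle term for $\tau^jM$ is $\tau^jE$, for all $j\in\mathbb Z$.

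**(AR2)** Let $0\to X\xrightarrow{f}Y\xrightarrow{g}C\to0$ be exact and nonsplit. Then $f$ is irreducible if and only if, for every $h:N\to C$, either $h$ factors through $g$ or $g$ factors through $h$.

**(AR3)** (Auslander) A component whose modules have bounded length contains all indecomposable modules of its block. In particular, it is not regular.

**(AR4)** Let $M$ be indecomposable and nonprojective, with minimal projective presentation $P_1\to P_0\to M\to0$. Let $\nu$ be the Nakayama functor. Then $0\to\tau M\to\nu P_1\to\nu P_0$ is a minimal injective copresentation. In particular, the length of $\tau M$ is bounded in terms of the length of $M$.

### 2.2. Ultrapowers

To prove Theorems A–C we may assume that $\Lambda$ is connected. Its centre $R$ is then a local artinian ring, with maximal ideal $\mathfrak m$ and residue field $k$. Let $I$ be the injective hull of the $R$-module $k$, and put $D_0=\operatorname{Hom}_R(-,I)$.

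We shall use the following observation twice.

**(F)** Let $Q$ be a flat commutative $R$-algebra such that $Q/\mathfrak mQ$ is a field. Then $Q$ is local artinian, and $Q\otimes_RI$ is the injective hull of its residue field.

Indeed, flatness shows that $Q$ and $Q\otimes_RI$ have the same finite length over $Q$, and that $Q\otimes_RI$ has simple socle.

Fix a nonprincipal ultrafilter on $\mathbb N$. "Almost all $i$" refers to this ultrafilter, and $Z^*$ denotes the ultrapower of $Z$. The functor $(-)^*$ is exact, and $Z^*=R^*\otimes_RZ$ for finitely generated $R$-modules $Z$. Thus $R^*$ is flat, hence free, over $R$.

By (F), $R^*$ is local artinian with residue field $k^*$, and $D=\operatorname{Hom}_{R^*}(-,I^*)$ is its standard duality. Put
$$A=\Lambda^*=R^*\otimes_R\Lambda .$$
This is an artin $R^*$-algebra with radical $J^*=JA$. We write $\ell$ for length over $R^*$.

**Convention.** Unless otherwise stated, $A$-modules are finitely generated. We also regard them as $\Lambda$-modules, usually of infinite length.

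Call a family $(M_i)$ of $\Lambda$-modules *bounded* if the lengths are bounded. Such a family has presentation matrices of a common size, so its ultraproduct $[M_i]$ is an $A$-module. Conversely, every $A$-module is the cokernel of a matrix over $A$, and so has this form. Presentations also give
$$\operatorname{Hom}_A([M_i],[N_i])=[\operatorname{Hom}_\Lambda(M_i,N_i)],$$
compatibly with composition. This has the following consequences.

- Indecomposability, isomorphism, and being a split monomorphism or split epimorphism hold in the ultraproduct exactly when they hold for almost all $i$.
- $\ell([M_i])$ equals the $R$-length of $M_i$ for almost all $i$.
- An ultraproduct of left, or right, almost split maps between bounded families is again left, or right, almost split. To see this, write a test map as an ultraproduct and factor it for almost all $i$.

In particular, the ultraproduct of a bounded family of almost split sequences is almost split.

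**Definition.** An $A$-module is *constant* if it is isomorphic to $Z^*$ for a $\Lambda$-module $Z$ of finite length. It is *transcendental* if it has no nonzero constant summand.

Summands of constant modules are constant. Since $D(Z^*)=(D_0Z)^*$, duality preserves both notions. Projective and injective $A$-modules are constant.

If $Z$ is indecomposable, the ultrapowers of the almost split maps starting and ending at $Z$ are almost split. Hence all neighbours of $Z^*$ are constant. Therefore *the component of a transcendental indecomposable $A$-module is regular and consists of transcendental modules.*

Let $Z$ be a $\Lambda$-module of finite length and $N$ an $A$-module. A $\Lambda$-map $b:Z\to N$ has a unique $A$-linear extension $b^\sharp:Z^*\to N$.

For an $A$-module $Y$, put
$$\mathcal E(Y)=\operatorname{End}_\Lambda(Y).$$
Scalar multiplication gives a ring map $R^*\to\mathcal E(Y)$, whose image need not be central. Thus $Y$ is a faithful $\mathcal E(Y)$-module of finite length. It follows that $\operatorname{rad}\mathcal E(Y)$ is nilpotent.

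**Lemma 2.1.** *Let $Y$ be transcendental, and let $Z$ be a $\Lambda$-module of finite length. Every element of $\mathcal E(Y)$ that factors $\Lambda$-linearly through $Z$ or $Z^*$ lies in the nilpotent ideal $\operatorname{rad}\mathcal E(Y)$.*

*Proof.* Let $Z_0$ be an indecomposable $\Lambda$-module of finite length, with left almost split map $j:Z_0\to E$. For any $\Lambda$-map $b:Z_0\to Y$, the map $b^\sharp$ is not a split monomorphism. So it factors through $j^*$. Restricting to $Z_0\subseteq Z_0^*$ shows that $b$ factors through $j$. Hence $Y$ has no nonzero $\Lambda$-summand of finite length. Consequently, every composite $Z\to Y\to Z$ lies in $\operatorname{rad}\operatorname{End}_\Lambda(Z)$.

As $\Lambda$-modules, both $Z$ and $Z^*$ are direct sums $Z^{(B)}$ of copies of $Z$. Let $u=ca$, with $a:Y\to Z^{(B)}$ and $c:Z^{(B)}\to Y$. For $w\in\mathcal E(Y)$, the map $awc$ is a column-finite matrix with entries in the nilpotent ideal $\operatorname{rad}\operatorname{End}_\Lambda(Z)$. So $awc$ is nilpotent, and hence so is $wu=wca$. Thus $u$ generates a nil left ideal and lies in the radical. ∎

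## 3. Irreducible maps split over $\Lambda$

**Theorem 3.1.** *Let $0\to X\xrightarrow{f}Y\xrightarrow{g}C\to0$ be an exact sequence of $A$-modules with $Y$ transcendental. If $f$ or $g$ is irreducible, then the sequence splits over $\Lambda$.*

The proof uses two copies of the scalars. Put
$$S=R^*\otimes_RR^*,\qquad \mathfrak p=\mathfrak mS.$$
For every $k$-space $V$, the natural map $k^*\otimes_kV\to V^*$ is injective, as one sees on finite-dimensional subspaces. Taking $V=k^*$ embeds the ring $S/\mathfrak p=k^*\otimes_kk^*$ in a field. So $\mathfrak p$ is prime.

For an $R^*$-module $N$, put
$$\widetilde N=R^*\otimes_RN=S\otimes_{R^*}N,$$
where $S$ is an $R^*$-module through its second factor. This is an $S$-module. Let $\mu_N:\widetilde N\to N$ be multiplication.

If $N$ is an $A$-module, then $\Lambda$ acts on $\widetilde N$. We make $\widetilde N$ an $A$-module, not necessarily finitely generated, by letting $R^*$ act through the **first** factor. It is the directed union of the constant modules $Z^*$, where $Z$ runs through the $\Lambda$-submodules of $N$ of finite length.

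Let $s\in S\setminus\mathfrak p$. Multiplication by $s$ is an endomorphism of $S$, which is a free $R^*$-module through the second factor. Modulo $\mathfrak m$ this endomorphism is injective, so it has a left inverse modulo $\mathfrak m$. As $\mathfrak m$ is nilpotent, it has an $R^*$-linear left inverse $\rho$ on $S$. Tensoring with $N$ gives maps
$$\rho_N:\widetilde N\to\widetilde N,\qquad \rho_N(sz)=z. \tag{1}$$
These maps are natural in $N$. In particular, they are $\Lambda$-linear when $N$ is an $A$-module.

By (1), the module $\Omega=R^*\otimes_RI^*=S\otimes_RI$ embeds in its localization $\Omega_{\mathfrak p}=S_{\mathfrak p}\otimes_RI$. By (F), $\Omega_{\mathfrak p}$ is injective over $S_{\mathfrak p}$, and therefore over $S$.

**Lemma 3.2.** *Let $g:Y\to C$ and $h:Y\to\widetilde C$ be $A$-linear. Suppose that, for every $\pi\in\operatorname{Hom}_R(R^*,R)$, the restriction of $(\pi\otimes1)h:Y\to C$ to each $\Lambda$-submodule of finite length factors $\Lambda$-linearly through $g$. Then*
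$$\mu_Ch=gu$$
*for some $u\in\mathcal E(Y)$ that factors $\Lambda$-linearly through a constant module.*

*Proof.* For an $A$-module $N$, make $DN\otimes_\Lambda Y$ an $S$-module by
$$(r\otimes r')(\eta\otimes y)=r'\eta\otimes ry.$$
It is finitely generated over $S$. Consider the $S$-linear maps
$$\theta:DC\otimes_\Lambda Y\to\Omega,\qquad \gamma\otimes y\mapsto(1\otimes\gamma)(h(y)),$$
$$G:DC\otimes_\Lambda Y\to DY\otimes_\Lambda Y,\qquad \gamma\otimes y\mapsto\gamma g\otimes y.$$

We claim that $\theta$ vanishes on $\ker G$. Let $\omega=\sum_j\gamma_j\otimes y_j\in\ker G$. Tensor products commute with direct limits. So there is a $\Lambda$-submodule $Z\subseteq Y$ of finite length, containing the $y_j$, such that
$$\sum_j\gamma_jg\otimes y_j=0\quad\text{in }DY\otimes_\Lambda Z.$$
Given $\pi$, write $(\pi\otimes1)h|_Z=gw$ with $w:Z\to Y$ a $\Lambda$-map. Applying the map $\eta\otimes z\mapsto\eta(wz)$ to the last equation gives
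$$(\pi\otimes1)\theta(\omega)=\sum_j\gamma_j(gw(y_j))=0.$$
This holds for every $\pi$, and $R^*$ is free over $R$. Hence $\theta(\omega)=0$, as claimed.

Since $\Omega_{\mathfrak p}$ is injective, $\theta=\theta'G$ for some $S$-map $\theta':DY\otimes_\Lambda Y\to\Omega_{\mathfrak p}$. By finite generation, there is $s\in S\setminus\mathfrak p$ such that $s\theta'$ takes values in $\Omega$.

Let $R^*$ act on $\Omega$ through the second factor. Then $\operatorname{Hom}_{R^*}(DY,\Omega)=\widetilde Y$, because $R^*$ is free over $R$ and $DY$ is finitely generated. We can therefore define $a:Y\to\widetilde Y$ by
$$(1\otimes\eta)(a(y))=s\theta'(\eta\otimes y)\qquad(\eta\in DY).$$
The map $a$ is $\Lambda$-linear because the tensor product is over $\Lambda$. It is linear for the first copy of $R^*$ because $\theta'$ is $S$-linear. So $a$ is $A$-linear. The identity $\theta'G=\theta$ gives
$$(1\otimes g)a=sh.$$

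Choose $\rho$ as in (1), and put $u=\mu_Y\rho_Ya$. By naturality,
$$gu=\mu_C\rho_C(1\otimes g)a=\mu_C\rho_C(sh)=\mu_Ch.$$
Finally, $a(Y)$ is finitely generated over $A$, so it lies in a constant submodule of $\widetilde Y$. The map $u$ factors through this submodule. ∎

*Proof of Theorem 3.1.* Suppose first that $f$ is irreducible. Then $g\ne0$.

Call a $\Lambda$-map $b:Z\to C$, with $Z$ of finite length, *dominant* if $g$ factors $A$-linearly through $b^\sharp$. If $b$ is not dominant, then $b^\sharp$ factors through $g$ by (AR2), and hence so does $b$. We show that dominant maps do not exist.

Suppose that one exists. Then there is a dominant map $b:Z\to C$ with the following property.

> $(\dagger)$ For every $\Lambda$-map $v:Y\to Z$ and every $\Lambda$-submodule $Z'\subseteq Y$ of finite length, the map $bv|_{Z'}$ is not dominant.

Otherwise, starting from any dominant map $b_0:Z_0\to C$, we obtain dominant maps
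$$b_0v_1\iota_1v_2\iota_2\cdots v_n\iota_n\qquad(n\ge1).$$
Here $\iota_j:Z_j\to Y$ is the inclusion of a submodule of finite length, and $v_j:Y\to Z_{j-1}$. By Lemma 2.1, each $\iota_jv_{j+1}$ lies in the nilpotent ideal $\operatorname{rad}\mathcal E(Y)$. So the displayed map is zero for large $n$. A zero map is not dominant, a contradiction.

Take a dominant $b$ satisfying $(\dagger)$. Write $g=b^\sharp a$, with $a:Y\to Z^*=R^*\otimes_RZ$ an $A$-map. Put
$$h=(1\otimes b)a:Y\to\widetilde C,$$
so that $\mu_Ch=g$. For $\pi\in\operatorname{Hom}_R(R^*,R)$ we have $(\pi\otimes1)h=bv$, where $v=(\pi\otimes1)a:Y\to Z$. By $(\dagger)$, the restrictions of $bv$ to submodules of finite length are not dominant. Hence they factor through $g$.

Lemma 3.2 now gives $g=gu$, and $u$ is nilpotent by Lemma 2.1. Thus $g=0$, a contradiction.

We have shown that every $\Lambda$-map from a module of finite length to $C$ factors through $g$. So the sequence is pure exact over $\Lambda$.

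For an $A$-module $N$ and an arbitrary $\Lambda$-module $W$, there is a natural isomorphism
$$\operatorname{Hom}_\Lambda(W,N)\cong\operatorname{Hom}_{R^*}(DN\otimes_\Lambda W,I^*), \tag{2}$$
where $R^*$ acts through $DN$. By purity, $DX\otimes_\Lambda X\to DX\otimes_\Lambda Y$ is injective. By (2), $\operatorname{Hom}_\Lambda(Y,X)\to\operatorname{Hom}_\Lambda(X,X)$ is surjective. So the sequence splits.

Now suppose that $g$ is irreducible. By the case just proved, $0\to DC\to DY\to DX\to0$ splits over $\Lambda^{\mathrm{op}}$. It therefore stays exact under $-\otimes_\Lambda C$. By (2), the original sequence stays exact under $\operatorname{Hom}_\Lambda(C,-)$, so it splits. ∎

## 4. A $\tau$-invariant additive function

Let $M$ be an $A$-module. Its composition factors over $\mathcal E(M)$ are $R^*$-modules of finite length. Define
$$m(M)=\sum_V\ell(V),$$
where $V$ runs through the isomorphism classes of these composition factors, **each counted once**. Then $m(M)>0$ for $M\ne0$.

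**Lemma 4.1.** *If an exact sequence $0\to X\to Y\to C\to0$ of $A$-modules splits over $\Lambda$, then $m(Y)=m(X)+m(C)$.*

*Proof.* Put $\mathcal E=\mathcal E(Y)$. Let $e\in\mathcal E$ be an idempotent with image $X$, and put $e'=1-e$. We identify $\mathcal E(X)$ with $e\mathcal Ee$, $C$ with $e'Y$, and $\mathcal E(C)$ with $e'\mathcal Ee'$. Then $r\in R^*$ acts on $X$ as $ere$ and on $C$ as $e're'$. Moreover $e're=0$, since $X$ is an $R^*$-submodule.

The functor $V\mapsto eV$ is exact. It induces a bijection from the isomorphism classes of simple $\mathcal E$-modules with $eV\ne0$ to those of simple $e\mathcal Ee$-modules. The same holds for $e'$. Hence
$$m(X)=\sum_V\ell(eV),\qquad m(C)=\sum_V\ell(e'V).$$
Here $V$ runs through the distinct composition factors of $Y$, and $r$ acts as $ere$ and $e're'$ respectively.

Since $e're=0$, the sequence $0\to eV\to V\to e'V\to0$ is an exact sequence of $R^*$-modules for these actions. Summing lengths gives the result. ∎

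**Lemma 4.2.** *If $M$ is an indecomposable nonprojective $A$-module, then $m(\tau M)=m(M)$.*

*Proof.* Let $P_1\xrightarrow{\varphi}P_0\to M\to0$ be a minimal projective presentation over $A$. The Nakayama functor of $A$ is
$$\nu=DA\otimes_A-=D_0\Lambda\otimes_\Lambda-.$$
Since $A$ is free over $\Lambda$, the $P_i$ are projective over $\Lambda$, and the $\nu P_i$ are injective over $\Lambda$.

For every projective $\Lambda$-module $P$, the natural map
$$P\longrightarrow\operatorname{Hom}_\Lambda(D_0\Lambda,\,D_0\Lambda\otimes_\Lambda P) \tag{3}$$
is an isomorphism. Indeed, this holds for $P=\Lambda$, and both sides commute with direct sums. So $D_0\Lambda\otimes_\Lambda-$ is fully faithful on all projective $\Lambda$-modules.

Consider the ring
$$\Xi=\{(u_1,u_0)\in\mathcal E(P_1)\times\mathcal E(P_0):\varphi u_1=u_0\varphi\},$$
with the diagonal map $R^*\to\Xi$. It acts on $P_i$, $M$, $\nu P_i$ and $\tau M$. These actions commute with $\Lambda$ and extend the actions of $R^*$.

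By projectivity, $\Xi\to\mathcal E(M)$ is surjective. By injectivity and full faithfulness, $\Xi\to\mathcal E(\tau M)$ is surjective. Write $c(N)$ for the set of isomorphism classes of $\Xi$-composition factors of $N$. It suffices to prove $c(M)=c(\tau M)$.

For each of the modules $N$ just listed,
$$c(N/JN)=c(N)=c(\operatorname{soc}N). \tag{4}$$
To see this, let $x_1,\dots,x_t$ generate $J^i$ over $R$. Multiplication by these elements gives a $\Xi$-linear surjection and a $\Xi$-linear injection
$$(N/JN)^t\twoheadrightarrow J^iN/J^{i+1}N,\qquad \operatorname{soc}^{i+1}N/\operatorname{soc}^iN\hookrightarrow(\operatorname{soc}N)^t,$$
where $\operatorname{soc}^iN$ is the annihilator of $J^i$ in $N$. This proves (4).

Similarly, as a $\Xi$-module, $\nu P_i$ is a quotient of a finite power of $P_i$. By (3), $P_i$ embeds in a finite power of $\nu P_i$. So $c(P_i)=c(\nu P_i)$.

By minimality, $P_0/JP_0=M/JM$, and $P_1/JP_1$ is a quotient of $\operatorname{im}\varphi\subseteq P_0$. Thus (4) gives
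$$c(P_1)\subseteq c(P_0)=c(M).$$
By (AR4), $\operatorname{soc}\nu P_1=\operatorname{soc}\tau M$ and $\operatorname{soc}\nu P_0\subseteq\operatorname{im}\nu\varphi$. Thus (4) gives
$$c(\nu P_0)\subseteq c(\nu P_1)=c(\tau M).$$
So all these sets are equal. ∎

## 5. Transcendental components

**Theorem 5.1.** *Every transcendental indecomposable $A$-module is ordinary.*

*Proof.* Let $\Gamma$ be a component of transcendental modules. Let $M\in\Gamma$, with almost split sequence $0\to\tau M\to E\to M\to0$. Theorem 3.1 and Lemmas 4.1 and 4.2 give
$$m(E)=2m(M). \tag{5}$$

Let $E'\ne0$ be a summand of $E$. By Theorem 3.1, each of the irreducible maps $\tau M\to E'$ and $E'\to M$ is a proper monomorphism or a proper epimorphism that splits over $\Lambda$. Along each of them, $m$ and $\ell$ therefore change strictly and in the same direction. Since $m(\tau M)=m(M)$, exactly one of the following holds.

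- $E'$ is *small*: $m(E')<m(M)$, and $E'$ is shorter than both $M$ and $\tau M$.
- $E'$ is *large*: $m(E')>m(M)$, and $E'$ is longer than both $M$ and $\tau M$.

We count $0$ as small. By (5), in any decomposition $E=E'\oplus E''$, one summand is small and the other is large. In particular, $M$ is ordinary if $\alpha(M)\le2$.

Let $N$ be an indecomposable summand of $E$. Then $\tau M$ is a summand of the middle term for $N$, so $2m(N)\ge m(M)$ by (5). Hence a summand of $E$ with at least two indecomposable summands cannot be small. It follows that $\alpha(M)\le3$, and that
$$\alpha(M)=3\ \Longrightarrow\ \text{all three indecomposable summands of $E$ are small}. \tag{6}$$
This holds for every $M\in\Gamma$. It remains to exclude $\alpha(M)=3$.

Suppose that $N$ is a small indecomposable summand of the middle term for some $N'\in\Gamma$. Then $\tau N'$ is a large indecomposable summand of the middle term for $N$. By (6), $\alpha(N)\le2$. So $N$ is ordinary, $N^+=\tau N'$, and $N^-$ is small.

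Now assume $\alpha(M)=3$. For each of the three summands $N$ of $E$, we can form the sequence $N,N^-,N^{--},\dots$. Lengths decrease, so each sequence reaches zero. We obtain a finite tree $\Delta$ with three arms and a module $N_x\in\Gamma$ at each vertex $x$. The centre carries $M$, and the arms carry the nonzero terms of the three sequences.

Let $|x|$ be the distance from $x$ to the centre. For $n\in\mathbb Z$ with $n\equiv|x|\pmod2$, put
$$N(x,n)=\tau^{(n-|x|)/2}N_x.$$
Write $y\sim x$ for adjacency in $\Delta$. By construction and (AR1), there are almost split sequences
$$0\to N(x,n+1)\to\bigoplus_{y\sim x}N(y,n)\to N(x,n-1)\to0\qquad(n\not\equiv|x|). \tag{7}$$
The modules $N(x,n)$ are thus closed under taking neighbours, so they exhaust $\Gamma$.

Put $m_x=m(N_x)$. By (5), $2m_x=\sum_{y\sim x}m_y$. Define
$$L_n=\sum_{|x|\equiv n}m_x\,\ell(N(x,n)).$$
By (7),
$$L_{n+1}+L_{n-1}=\sum_{|y|\equiv n}\Big(\sum_{x\sim y}m_x\Big)\ell(N(y,n))=2L_n.$$
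So $(L_n)_{n\in\mathbb Z}$ is a two-sided arithmetic progression of positive integers, and is therefore constant. The modules in $\Gamma$ then have bounded length. Since $\Gamma$ is regular, this contradicts (AR3). ∎

## 6. Proofs of Theorems A, B and C

**Proof of Theorem A.** Suppose that $M_1,M_2,\dots$ are pairwise nonisomorphic indecomposable modules of bounded length, none of them ordinary. After discarding finitely many, none is projective or injective.

The ultraproduct $M=[M_i]$ is indecomposable. It is transcendental, because the ultrafilter is nonprincipal. The almost split sequences $0\to\tau M_i\to E_i\to M_i\to0$ form a bounded family by (AR4). Their ultraproduct is therefore the almost split sequence ending in $M$.

By Theorem 5.1, $[E_i]\cong M^+\oplus M^-$ as in the definition of an ordinary module. Write $M^+$ and $M^-$ as ultraproducts of bounded families. The decomposition, the indecomposability statements and the length inequalities then hold for almost all $i$. So almost all $M_i$ are ordinary, a contradiction. ∎

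The next lemma is the familiar description of quasi-serial components; compare [R1, ABPRS].

**Lemma 6.1.** *A component $\Gamma$ consisting of ordinary modules is quasi-serial.*

*Proof.* The component is regular. For $M\in\Gamma$, the irreducible monomorphism $\tau M\to M^+$ shows that $(M^+)^-=\tau M$.

Choose $X_1\in\Gamma$ of minimal length, so that $X_1^-=0$. Put $X_0=0$ and $X_{n+1}=X_n^+$ for $n\ge1$. We claim that, for all $j\in\mathbb Z$ and $n\ge1$,
$$(\tau^jX_n)^+=\tau^jX_{n+1},\qquad(\tau^jX_n)^-=\tau^{j+1}X_{n-1}. \tag{8}$$
By (AR1), the middle term for $\tau^jX_n$ is $\tau^jX_{n+1}\oplus\tau^j(X_n^-)$. This proves (8) for $n=1$. For $n>1$, induction gives $\tau^jX_n=(\tau^jX_{n-1})^+$. Hence
$$(\tau^jX_n)^-=\tau^{j+1}X_{n-1}=\tau^j(X_n^-),$$
and cancellation gives the other formula.

By (8), the modules $\tau^jX_n$ exhaust $\Gamma$, and their meshes are those of $\mathbb ZA_\infty$. Repeatedly applying $(-)^-$ and $(-)^+$ shows that $\tau^jX_n\cong\tau^{j'}X_{n'}$ if and only if $n=n'$ and $\tau^jX_1\cong\tau^{j'}X_1$. So $\Gamma$ is $\mathbb ZA_\infty/\langle\tau^r\rangle$ if $X_1$ has $\tau$-period $r$, and is $\mathbb ZA_\infty$ if $X_1$ is not periodic. ∎

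**Proof of Theorem B.** By Theorem A, only countably many indecomposable modules are not ordinary. By Lemma 6.1, every component that is not quasi-serial contains one of them. ∎

**Proof of Theorem C.** Modules with simple top or simple socle are indecomposable and have bounded length. Suppose that infinitely many nonprojective ones have $\alpha\ge2$. We may assume that all have simple top, or that all have simple socle.

As in the proof of Theorem A, their ultraproduct $M$ is transcendental. It has simple top or simple socle, and $\alpha(M)\ge2$. By Theorem 5.1, there is an irreducible monomorphism $M^-\to M$ with $M^-\ne0$. Its cokernel $C$ is nonzero.

By Theorem 3.1, the sequence $0\to M^-\to M\to C\to0$ splits over $\Lambda$. So it stays exact under $\Lambda/J\otimes_\Lambda-$ and under $\operatorname{Hom}_\Lambda(\Lambda/J,-)$. These functors give the top and the socle of an $A$-module. Hence neither the top nor the socle of $M$ is simple, a contradiction. ∎

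**Corollary 6.2.** *A representation-infinite finite-dimensional algebra over an uncountable algebraically closed field $k$ has exactly $|k|$ quasi-serial components.*

*Proof.* Such an algebra has a one-parameter family of pairwise nonisomorphic indecomposable modules, by Bongartz's representation embedding [Bo]; see also [CT, Section 2]. So it has exactly $|k|$ indecomposable modules. Each component is locally finite, hence countable. There are thus $|k|$ components, and Theorem B applies. ∎

## 7. Irreducible maps between uniserial modules

This section is independent of Sections 3–6. As in [BM], let $\Lambda$ be the quotient of a path algebra over a field $k$ by an admissible ideal. Oriented cycles are allowed. Paths are composed from right to left, all modules are finite-dimensional, and now $D=\operatorname{Hom}_k(-,k)$.

By [BM, Proposition 3.1], an irreducible map between uniserial modules is, up to isomorphism, a radical embedding $JU\to U$ or a projection $U\to U/\operatorname{soc}U$. The two cases are dual, so it suffices to treat the first.

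Let $U$ be uniserial of length $n\ge2$. Let $p$ be a *mast* of $U$, that is, a path of length $n-1$ with $pU\ne0$. Let $e$ and $e'$ be its initial and final vertices. Choose $x=ex\in U\setminus JU$, so that $px$ spans $\operatorname{soc}U$. Choose $y=ye'\in DU$ with $y(px)=1$. Put
$$K=\{a\in\Lambda e:ax=0\},\qquad K'=\{a\in e'\Lambda:ya=0\}.$$
Then $U\cong\Lambda e/K$, $DU\cong e'\Lambda/K'$ and $Jp\subseteq K$.

**Theorem D.** *The embedding $JU\to U$ is irreducible if and only if the following conditions hold.*

1. *$K=Jp$.*
2. *There are $r_1,\dots,r_t\in Je'$ such that the classes of the $r_ip$ form a basis of $Jp/J^2p$, and such that for each $a\in K'$ there is $w\in pJ$ with $r_ia=r_iw$ for all $i$.*

The proof develops the case distinction in the sufficiency proof of [BM]. The additional point is that one universal test module suffices.

*Proof.* Let $\kappa=(\kappa_1,\dots,\kappa_t)$ be any tuple of generators of the left module $K$. Regard $\kappa$ as an element of the right module $\Lambda^t$. Put $T=\Lambda^t/\kappa J$, and let $\bar\kappa\in T$ be the class of $\kappa$.

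Maps $h:X\to U/JU$ correspond to elements $\xi\in DX$ with $\xi e=\xi$ and $\xi J=0$. The projection $g:U\to U/JU$ corresponds to $yp$. We make two observations.

- The map $h$ factors through $g$ if and only if some homomorphism $DU\to DX$ sends $yp$ to $\xi$.
- The map $g$ factors through $h$ if and only if some $z\in X$ satisfies $\xi(z)\ne0$ and $\kappa_iz=0$ for all $i$. By linear algebra, this *fails* exactly when $\xi=\sum_i\xi_i\kappa_i$ for some $\xi_i\in DX$. So it fails exactly when some homomorphism $T\to DX$ sends $\bar\kappa$ to $\xi$.

By (AR2), the embedding is irreducible if and only if every $\xi$ that is an image of $\bar\kappa$ is also an image of $yp$. We may take $DX=T$ and $\xi=\bar\kappa$. So irreducibility is equivalent to the existence of a homomorphism $DU\to T$ sending $yp$ to $\bar\kappa$. In terms of the image of $y$, this says:
$$\text{there is }r\in(\Lambda e')^t\text{ with }\quad rp-\kappa\in\kappa J\quad\text{and}\quad rK'\subseteq\kappa J. \tag{9}$$

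If conditions 1 and 2 hold, then $\kappa=rp$ generates $K$ by Nakayama's lemma, and (9) holds.

Conversely, suppose that the embedding is irreducible. Choose $\kappa$ to represent a basis of $K/JK$, and take $r$ as in (9). Then $rp=\kappa v$ for some $v\in e+eJe$, which is a unit of $e\Lambda e$.

Since $v^{-1}x-x\in JU$ and $pJU=0$, we have
$$r_ipx=r_ipv^{-1}x=\kappa_ix=0.$$
As $\Lambda e'=ke'\oplus Je'$ and $Jpx=0$, this forces $r_i\in Je'$. Hence
$$Kv=\sum_i\Lambda r_ip\subseteq Jp\subseteq K.$$
Right multiplication by $v$ is an automorphism of $\Lambda e$. Comparing dimensions gives $Kv=Jp=K$, and the elements $r_ip=\kappa_iv$ represent a basis of $Jp/J^2p$. Finally,
$$rK'\subseteq\kappa J=\kappa vJ=rpJ,$$
which is the remaining part of condition 2. ∎

Now suppose that the quiver has no oriented cycles. Number the vertices of $p$ as $1,\dots,n$, and let $p_{j,i}$ be the subpath from $i$ to $j$.

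**Corollary 7.1** ([BM, Conjecture 3.2]). *The embedding $JU\to U$ of a uniserial module with mast $p$ is irreducible if and only if $U$ is not simple and conditions (a) and (b) hold.*

*(a) For every arrow $\beta$ from a vertex $i<n$ of $p$ to a vertex not on $p$, we have $\beta p_{i,1}\in Jp$. For every arrow $\delta:i\to j$ between vertices of $p$ that is not an arrow of $p$, we have $\delta p_{i,1}\in kp_{j,1}$.*

*(b) There is a set $\mathcal R\subseteq J$ such that the classes of the $rp$, for $r\in\mathcal R$, form a basis of $Jp/J^2p$, and such that:*

- *for every arrow $\gamma$ from a vertex not on $p$ to a vertex $j\ge2$ of $p$, there is $w\in pJ$ with $rp_{n,j}\gamma=rw$ for all $r\in\mathcal R$;*
- *for every $\delta:i\to j$ as in (a) and every $r\in\mathcal R$, we have $rp_{n,j}\delta\in k\,rp_{n,i}$.*

*Proof.* Sufficiency is proved in [BM, Section 3]. Suppose that the embedding is irreducible. Then $U$ is not simple, and Theorem D applies. Take $\mathcal R=\{r_1,\dots,r_t\}$.

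The module $U$ vanishes at the vertices not on $p$. So $\beta p_{i,1}\in K=Jp$ and $p_{n,j}\gamma\in K'$. This gives the assertions about $\beta$ and $\gamma$.

Let $\delta:i\to j$ be as in (a). Since $e_jU=kp_{j,1}x$, there is $c\in k$ with $\delta p_{i,1}x=cp_{j,1}x$. Then
$$\delta p_{i,1}-cp_{j,1}\in e_jK=e_jJp=0,$$
because there is no nontrivial path from $n$ to $j$. This completes (a).

The element $a=p_{n,j}\delta-cp_{n,i}$ satisfies $a=ae_i$ and annihilates $e_iU=kp_{i,1}x$. So $a\in K'$. Hence there is $w\in pJ$ with $ra=rwe_i$ for all $r\in\mathcal R$. But $we_i\in p\,e_1Je_i=0$, because there is no nontrivial path from $i$ to $1$. Thus $rp_{n,j}\delta=c\,rp_{n,i}$, which completes (b). ∎
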